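# On the number of components of a real surface of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the maximal number of connected components of the real part of a simply connected real surface of general type with geometric genus $p\ge3$, $p\ne6$. It equals $\lfloor 9p/2\rfloor+7$ if $p\equiv3,4,5\pmod 8$, and $\lfloor 9p/2\rfloor+6$ otherwise. The extremal surfaces lie on the Noether line. They are glued from two nodal real elliptic surfaces, which are constructed from polygons in the modular tessellation.

## 1. Introduction

### 1.1. Motivation and historical remarks

Harnack's theorem says that a real curve of genus $g$ has at most $g+1$ real components, and that this bound is attained in each genus. For surfaces, the Smith and Comessatti inequalities also bound the number $b_0(X_{\mathbb R})$ of components. The difficult question, which goes back to Hilbert's sixteenth problem, is the true maximum.

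Exact answers are known for surfaces of special type. The maximum is $10$ for $K3$-surfaces, and it is $5(p_g+1)$ for regular Jacobian elliptic surfaces, see [BM]. For elliptic surfaces, Degtyarev, Itenberg and Kharlamov [DIK] went much further. Using Orevkov's real *dessins d'enfants* [Or], they classified maximal and submaximal trigonal curves up to deformation, and applied this to the surfaces that cover them.

Much less is known in general type. Already for quintics, the maximum is only known to lie between $23$ and $25$, see [Kh]. Bihan [Bi] constructed numerical quintics with the largest possible first Betti number. Itenberg [It] and Haas [Ha] disproved Ragsdale's conjecture, so that the bound $b_0\le h^{1,1}/2$, valid for the elliptic surfaces above, fails badly for double planes. Brugallé [Br] showed that for double planes the classical inequalities are sharp *asymptotically*. I am not aware of an earlier exact answer for a series of simply connected surfaces of general type.

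### 1.2. Subject of the paper

A *real surface* is a nonsingular compact complex surface $X$ with an anti-holomorphic involution $\operatorname{conj}$. Its fixed point set is denoted by $X_{\mathbb R}$. Put

$$
H(p)=\begin{cases}\lfloor 9p/2\rfloor+7,&p\equiv3,4,5\pmod 8,\\ \lfloor 9p/2\rfloor+6,&\text{otherwise.}\end{cases}
$$

**1.2.1. Theorem.** *Let $X$ be a real surface of general type with $H_1(X;\mathbb Z_2)=0$ and $p_g(X)=p\ge3$, $p\ne6$. Then $b_0(X_{\mathbb R})\le H(p)$.*

**1.2.2. Theorem.** *For each $p\ge3$ there is a simply connected minimal real surface $X$ of general type with $p_g(X)=p$, $K_X^2=2p-4$, and $b_0(X_{\mathbb R})\ge H(p)$.*

Together, these statements form a Harnack theorem for simply connected surfaces of general type. The first values of the maximum are as follows.

| $p_g$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|---|---|---|---|
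| $\max b_0$ | 20 | 25 | 29 | 33 or 34 | 37 | 42 | 46 | 51 | 56 | 61 | 65 |

The case $p_g=6$ remains undecided. The paper also does not settle the case of quintics, or the deformation questions raised in [DIK].

### 1.3. Tools

Theorem 1.2.1 follows by combining classical restrictions. The main work is to show that no further restriction exists.

We glue two real trigonal curves that are singular over the same points of the base. The result is the branch curve of a genus two fibration. The gluing is an instance of Viro's patchworking [Vi], and the idea of patchworking pieces obtained from real dessins is due to Brugallé [Br].

What is new is a family of trigonal curves, and a choice of their nodes, for which the gluing loses no component against the upper bound. We encode these curves by hyperbolic polygons. This is a variant of the dessins of [Or] and [DIK], close in spirit to the elliptic modular surfaces of [Sh].

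### 1.4. Contents of the paper

Section 2 proves Theorem 1.2.1. The trigonal curves are constructed in Section 3 and glued in Section 4. Section 5 contains the proof of Theorem 1.2.2 and some open questions.

## 2. Restrictions

### 2.1. Classical results

We use the following facts. For (1) and (2) see [DK]; for (3) and (4) see [Ho].

1. *Smith inequality.* For a real surface, $\dim H_*(X_{\mathbb R};\mathbb Z_2)=\dim H_*(X;\mathbb Z_2)-2u$ with an integer $u\ge0$.
2. *Congruences of Rokhlin and Gudkov–Krakhnov–Kharlamov.* If $u=0$, then $\chi(X_{\mathbb R})\equiv\sigma(X)\pmod{16}$. If $u=1$, then $\chi(X_{\mathbb R})\equiv\sigma(X)\pm2\pmod{16}$.
3. *Noether inequality.* A minimal surface of general type has $K^2\ge2p_g-4$.
4. *Horikawa's theorem.* A minimal surface of general type with $K^2=2p_g-4$ is simply connected. If $p_g=5$ or $p_g\ge7$, it has a fibration by curves of genus two.

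### 2.2. Proof of Theorem 1.2.1

The $(-1)$-curves of $X$ are disjoint, so they can be contracted equivariantly. This does not change $b_0(X_{\mathbb R})$. Hence we may assume that $X$ is minimal.

Write $K^2=2p-4+\delta$, where $\delta\ge0$. Since $H_1(X;\mathbb Z_2)=0$, Noether's formula gives

$$
\dim H_*(X;\mathbb Z_2)=10p+16-\delta,\qquad h^{1,1}=8p+14-\delta,\qquad \sigma=-6p-12+\delta .
$$

The $(-1)$-eigenspace of $\operatorname{conj}^*$ on $H^{1,1}$ contains $K$. Denote its dimension by $v+1$. As $\operatorname{conj}^*$ interchanges $H^{2,0}$ and $H^{0,2}$, the Lefschetz formula gives $\chi(X_{\mathbb R})=h^{1,1}-2v$. For a closed $2$-manifold, $4b_0=\dim H_*(\,\cdot\,;\mathbb Z_2)+\chi$. Thus

$$
2b_0(X_{\mathbb R})=9p+15-(u+v+\delta). \tag{2.1}
$$

Moreover, $\chi(X_{\mathbb R})-\sigma\equiv-2(p+v+\delta-5)\pmod{16}$, and 2.1(2) becomes

$$
u=0\ \Longrightarrow\ p+v+\delta\equiv5,\qquad u=1\ \Longrightarrow\ p+v+\delta\equiv4\text{ or }6\pmod 8. \tag{2.2}
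$$

First, let $v+\delta\ge1$.

- If $u+v+\delta\ge3$, then $b_0\le\lfloor9p/2\rfloor+6$.
- If $u+v+\delta=2$, then (2.2) gives $p\equiv3$ or $5\pmod8$, and $b_0=H(p)$.
- If $u+v+\delta=1$, then (2.2) gives $p\equiv4\pmod8$, and $b_0=H(p)$.

Now, let $v=\delta=0$. If $p=3$ or $4$, then $u\ge1$ by (2.2), and (2.1) gives $b_0\le20$ or $b_0\le25$, respectively.

If $p=5$ or $p\ge7$, let $F$ be a fiber given by 2.1(4), and let $F'$ be the conjugate curve. The class $F+F'$ is anti-invariant, hence proportional to $K$. From $K\cdot F=K\cdot F'=2$ and $F^2=F'^2=0$ we get $F\cdot F'=8/K^2$. This is not an integer, a contradiction. ∎

For $p=6$, formula (2.1) still gives $b_0\le34$.

## 3. Real trigonal curves and modular polygons

### 3.1. Ovals, barriers, and runs

We consider real polynomials

$$
f=x^3+a(t)x+b(t),\qquad \Delta=4a^3+27b^2 .
$$

If $\deg a\le4n$ and $\deg b\le6n$, we call $f$ a *curve of index $n$*. Generically, $w^2=f$ is then an elliptic surface with $p_g=n-1$.

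Near a real zero of $\Delta$ at which $b\neq0$ one has

$$
f=\bigl(x+2x_0(t)\bigr)\Bigl(\bigl(x-x_0(t)\bigr)^2+\rho(t)\Delta(t)\Bigr), \tag{3.1}
$$

where $\rho>0$ and $x_0$ has the sign of $b$. We use the following terms, all of which refer to subsets of the real $t$-line.

- An *oval* is a closed interval such that $\Delta<0$ in its interior, and both ends are simple zeros of $\Delta$ with $b<0$.
- A *node* is a double zero of $\Delta$ with $b\ne0$.
- A *barrier* is a node near which $b<0$ and $\Delta\ge0$.
- A *run of length $r$* is a closed interval on which $b<0$ and $\Delta\le0$, and which contains exactly $r$ zeros of $\Delta$. All of them must be nodes, and they must include both ends.

By (3.1), over an oval the region between the two smaller roots of $f$ is a compact component of $\{f\ge0\}$. Over a node, the curve $f=0$ has a nondegenerate double point. Over a barrier, the Hessian of $f$ at this point is negative definite. Over a run, all three roots are real, the largest one is simple, and the other two meet exactly over the nodes.

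### 3.2. Polygons

Let $J$ be the modular function on the upper half-plane, normalized by $J(e^{\pi i/3})=0$ and $J(i)=1$. All its zeros are triple, and all zeros of $J-1$ are double.

For reduced fractions, including $\infty=1/0$, put $\langle m/q,\,m'/q'\rangle=|mq'-m'q|$. A *mirror* is a geodesic whose ends $v,v'$ are rational or $\infty$ and satisfy $\langle v,v'\rangle=1$ or $2$. Up to $SL(2,\mathbb Z)$, a mirror is the line $\operatorname{Re}z=0$ in the first case and $\operatorname{Re}z=\frac12$ in the second. Accordingly, $J\ge1$ or $J\le1$ on it. Each mirror contains exactly one point where $J=1$.

**3.2.1.** Let $\Pi$ be a convex polygon bounded by mirrors. Assume that all its vertices are ideal except one, the *corner*, which is a zero of $J$ and has angle $\nu\pi/3$, $\nu\in\{1,2\}$.

Compose $J$ with a conformal map of the upper $t$-half-plane onto $\Pi$. By the reflection principle, the result extends to a real rational function $j(t)$. It has a zero of order $\nu$ at the corner. All its other zeros are triple, and all zeros of $j-1$ are double.

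The poles of $j$ are real and correspond to the ideal vertices. Suppose that the two mirrors at an ideal vertex $v$ have their other ends at $v'$ and $v''$. Then the order of the pole is

$$
\mu(v)=\frac{2\langle v',v''\rangle}{\langle v',v\rangle\langle v,v''\rangle}. \tag{3.2}
$$

Indeed, we may assume that $v=\infty$. Near $v$, the polygon is then a half-strip of width $w=|v'-v''|$. The local coordinate is $e^{\pi iz/w}$, whereas $1/J$ is asymptotically proportional to $e^{2\pi iz}$.

**3.2.2. Splitting the poles.** Near a pole of order $\mu$, choose a real coordinate $\zeta$ with $1/j=\pm\zeta^\mu$. Take a small disk $\{|\zeta^\mu|\le\theta\}$, $\theta<1$. Let $Q$ be any real monic polynomial of degree $\mu$ with sufficiently small roots.

The set $\{|Q|\le\theta\}$ is a disk. On the boundaries of the two disks, $Q$ and $\zeta^\mu$ define equivariantly isomorphic coverings of the circle. Cut out the first disk and glue in the second one, with the map $\pm1/Q$. By the Riemann existence theorem, the result is again a real rational function.

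Thus, each pole can be split into real poles with any prescribed sequence of multiplicities. The ramification over $0$ and $1$ does not change, and neither does the topological behavior of the function on the rest of the real line.

**3.2.3. The curve.** Let $j$ be obtained from $\Pi$ by such splittings, and let $D=\deg j$. Let $\ell$ be a real linear form vanishing at the corner. In view of the ramification of $j$, there are real binary forms $a_0,b_0,\Delta_0$ such that

$$
j=\frac{4\ell^\nu a_0^3}{\Delta_0},\qquad j-1=-\frac{27b_0^2}{\Delta_0}
$$

are reduced fractions. (Scale $\Delta_0$ to obtain the second equality, then extract a real cube root.)

Put $a=\ell^\nu a_0$ and $b=\ell^\nu b_0$. These forms have degrees $(D+2\nu)/3$ and $(D+2\nu)/2$, and

$$
\Delta=4a^3+27b^2=\ell^{2\nu}\Delta_0 .
$$

Hence, away from the corner, the zeros of $\Delta$ are the poles of $j$, with the same multiplicities. Furthermore, $\Delta<0$ where $j>1$, and $\Delta>0$ where $j<1$.

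Near the poles coming from one ideal vertex, $b$ has a constant sign. *These signs alternate along the complete sides of $\Pi$*, because each such side carries exactly one zero of $b$, and this zero is simple. In the polygons below, $\infty$ is a vertex, and we choose the sign of $b_0$ so that $b<0$ there.

### 3.3. The principal family

**3.3.1. Proposition.** *Let $n\ge2$, and let $r\equiv1\pmod4$, $5\le r\le4n-3$. Let either $e=1$ and $0\le s\le3$, or $e=2$ and $s=0$. Then there is a curve of index $n$ that has*

- *a run of length $r$,*
- *$s$ barriers,*
- *$n-2$ further nodes, and*
- *$5n+1-r-s-e$ ovals.*

*Its coefficients $a$ and $b$ both have a zero of order $e$ at $t=0$. If $e=2$, then $b\le0$ near $t=0$.*

*Proof.* Write $r=2k+3$ and $l=2n-3-k$. Then $k\ge1$ is odd and $l\ge0$ is even. Consider the polygon with consecutive ideal vertices

$$
\infty,\ -\tfrac12,\ 0,\ \tfrac1{2k+1},\ \tfrac1{2k-1},\ \dots,\ \tfrac13,\ 1,\ 3,\ \dots,\ 2l+1 .
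$$

Any two neighbors in this list are joined by a mirror. To close the polygon, follow the mirror from $2l+1$ to $2l+3$ until it meets the mirror $\operatorname{Re}z=2l+\frac72-e$, and then go up to $\infty$. The corner lies at height $\sqrt3/2$. It is a zero of $J$, and its angle is $e\pi/3$.

Formula (3.2) and the alternation of signs give the following table.

| vertex | order of the pole | sign of $b$ |
|---|---|---|
| $\infty$ | $4l+8-2e$ | $-$ |
| $-1/2$ | $1$ | $+$ |
| $0$ | $4k+6=2r$ | $-$ |
| $1/(2k+1)$ | $1$ | $+$ |
| $1/(2i+1)$, $\ 0<i<k$ | $2$ | $(-1)^{i+1}$ |
| $1$ | $4$ | $-$ |
| $2i+1$, $\ 0<i\le l$ | $2$ | $(-1)^{i+1}$ |

The orders add up to $D=6(k+l)+18-2e=12n-2e$, so that 3.2.3 yields a curve of index $n$. There are $(k-1)/2+l/2=n-2$ double poles of each sign.

Both sides at the vertex $0$ have $J\ge1$. At every other vertex of even order, both sides have $J\le1$. Split the poles as follows.

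- Split the pole at $0$ into $r$ double poles. This gives the run.
- Keep the $n-2$ double poles with $b>0$. These are the further nodes.
- Split the $n-2$ double poles with $b<0$, and the pole at $1$, into simple poles. This gives $n$ ovals.
- Split the pole at $\infty$ into $s$ double poles followed by $4l+8-2e-2s$ simple ones. This gives $s$ barriers and $2l+4-e-s$ ovals.

The number of ovals is $n+2l+4-e-s=5n+1-r-s-e$.

Choose the real coordinate $t$ so that the corner is at $t=0$ and the form $\Delta$ is positive at $t=\infty$. The vertical side from the corner to the vertex $\infty$ contains no point with $J=1$, so $b<0$ on it. For $e=2$, it follows that $b\le0$ on both sides of the corner. ∎

### 3.4. Raising the index

For odd $p$, we need a second curve whose index is larger by one and whose nodes are the same. It is obtained by inserting the following block at $t=0$.

**3.4.1. Lemma.** *For $e=1,2$ there is a real polynomial $g=x^3+A(t)x+B(t)$ with $\deg A=3+e$ and $\deg B=6+e$ that has $4+e$ ovals and a node at $t=0$. The leading coefficient of $B$ can be any nonzero real number if $e=1$, and any negative number if $e=2$.*

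*Proof.* Take the polygon with ideal vertices $\infty,-4,-2,0$. Close it by the mirror from $0$ to $2$ and the mirror $\operatorname{Re}z=e-\frac12$. Its corner has $\nu=3-e$.

The poles have orders $7+2e,\,1,\,2,\,2$, and the signs of $b$ are $-,+,-,+$. Split the first and third poles into simple ones. This gives $(3+e)+1$ ovals, and the last pole is a node.

Since $D+2\nu=18$, the forms in 3.2.3 have degrees $6$ and $9$. Put the corner at $t=\infty$ and the node at $t=0$. Then the degrees of $A$ and $B$ are as stated. For $e=2$, the leading coefficient of $B$ is negative, because $\deg B$ is even and $B<0$ on the side joining the corner to the vertex $\infty$. It remains to rescale $t$. ∎

**3.4.2. Proposition.** *Let $f$ be a curve as in Proposition 3.3.1. Assume that the number $m=r+s+n-2$ of its nodes equals $2n+2-e$. Then there is a curve $f'$ of index $n+1$ that has the same run, the same barriers, the same further nodes, and $4+e$ more ovals. In addition, $f'$ is singular over $t=0$.*

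*Proof.* Let $f=x^3+ax+b$, and put $\tilde f=x^3+t^4ax+t^6b$. This is a curve of index $n+1$ with the same ovals, run, barriers and nodes as $f$.

Let $(t_i,x_i)$, $i=1,\dots,m$, be the singular points of $\tilde f$ over the nodes. All $t_i$ are nonzero. Choose real polynomials $q$ and $\xi$ such that

$$
\begin{aligned}
&q(t_i)=0, && q\equiv1\bmod t^2, && \deg q\le m+1,\\
&\xi(t_i)=x_i, && \xi\equiv0\bmod t^3, && \deg\xi\le m+2 .
\end{aligned}
$$

Let $b=b_et^e+\cdots$ and $w=6+e$. Take $g$ as in Lemma 3.4.1, with $B=b_et^w+B_0$ and $\deg B_0<w$. For $\eta>0$ put

$$
A_\eta=\eta^{2w}A(t/\eta^3),\qquad B_\eta=\eta^{3w}B_0(t/\eta^3),\qquad
f_\eta=\tilde f+q\,(x-\xi)\,A_\eta+q^2B_\eta .
$$

The added coefficient of $x$ has degree at most $2n+6\le4n+4$. The added term free of $x$ has degree at most $4n+10\le6n+6$. Hence $f_\eta$ has index $n+1$.

As $\eta\to0$, one has $f_\eta\to\tilde f$. The added terms vanish to second order at each $(t_i,x_i)$, so the discriminant of $f_\eta$ is divisible by $\prod(t-t_i)^2$. Therefore, for small $\eta$, the nodes, the barriers and the run are preserved. The ovals move only slightly.

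On the other hand,

$$
\eta^{-3w}f_\eta(\eta^3t,\eta^wx)\longrightarrow g(t,x).
$$

Here we use that $a=O(t^e)$, that $\xi=O(t^3)$, and that $w<9$. Thus $f_\eta$ has $4+e$ new ovals near $t=0$.

Finally, $f_\eta\equiv\eta^{3w}g(t/\eta^3,x/\eta^w)\bmod t^2$, so $f_\eta$ is singular over $t=0$. ∎

## 4. Gluing two elliptic surfaces

**4.0.1. Theorem.** *Let $f_1$, $f_2$ be curves of indices $n_1$, $n_2$, where $\kappa=n_2-n_1\in\{0,1\}$ and $d=n_1+n_2\ge5$. Assume that both curves are singular over $d$ distinct points $t_1,\dots,t_d\in\mathbb R$. Assume also that these points include $s$ common barriers and all nodes of a common run of length $r\geq 2$. Let $\omega$ be the total number of ovals of the two curves.*

*Then there is a simply connected minimal real surface $X$ of general type with $p_g=d-2$, $K^2=2d-8$, and*

$$
b_0(X_{\mathbb R})\ge\omega+(r-1)+\max(s,1).
$$

The proof occupies the rest of this section.

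### 4.1. The branch curve

Put $c(t)=\prod_k(t-t_k)$. Since $d-1\le2n_i$, there is a real polynomial $\xi_i(t)$ of degree at most $2n_i$ whose graph passes through the $d$ singular points of $f_i$. Then

$$
f_i(t,x+\xi_i)=x^3+\alpha_ix^2+c\beta_ix+c^2\gamma_i,
$$

where $\alpha_i,\beta_i,\gamma_i$ are real polynomials of degrees at most $2n_i$, $4n_i-d$ and $6n_i-2d$, respectively. Put

$$
G_i(t,z)=c^{-2}f_i(t,cz+\xi_i)=cz^3+\alpha_iz^2+\beta_iz+\gamma_i .
$$

For $\varepsilon>0$ define

$$
\begin{aligned}
P(t,y)&=\gamma_1y^6+\beta_1y^5+\alpha_1y^4+cy^3+\varepsilon\alpha_2y^2+\varepsilon^2\beta_2y+\varepsilon^3\gamma_2\\
&=y^6G_1(t,1/y)+\varepsilon^3G_2(t,y/\varepsilon)-cy^3 .
\end{aligned}\tag{4.1}
$$

The coefficient of $y^{3+k}$ has degree at most $d-k\kappa$. Let $\Sigma$ be the Hirzebruch surface with the section $E=\{y=\infty\}$, $E^2=-\kappa$, and with fiber $F$. Then $P$ is a real section of $2L$, where

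$$
L=3E+\tfrac12(d+3\kappa)F .
$$

In particular, the sign of $P$ is well defined on $\Sigma_{\mathbb R}$.

The class $L$ is very ample. Hence there are real sections $P'$ of $2L$, arbitrarily close to $P$, that define nonsingular curves. Let $X$ be the real double covering $w^2=P'$.

The class $K_\Sigma+L=E+\frac12(d+\kappa-4)F$ is nef, its square is $d-4>0$, and it has $d-2$ independent sections. Thus $X$ is minimal and of general type, with $K^2=2d-8$ and $p_g=d-2$. By 2.1(4), it is simply connected.

The real part $X_{\mathbb R}$ projects onto $\{P'\ge0\}$. It therefore suffices to find, for some $\varepsilon$,

- a compact set $\Gamma\subset\Sigma_{\mathbb R}$ on which $P<0$, and
- $\omega+(r-1)+\max(s,1)$ *test points* at which $P>0$, lying in distinct components of $\Sigma_{\mathbb R}\smallsetminus\Gamma$.

Both conditions persist when $P$ is replaced by a nearby $P'$.

### 4.2. The signs of $P$

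We use the charts $z_1=1/y$ and $z_2=y/\varepsilon$. Formula (4.1) implies the following.

**(a)** As $\varepsilon\to0$, one has $y^{-6}P\to G_1$ in the chart $(t,z_1)$, and $\varepsilon^{-3}P\to G_2$ in the chart $(t,z_2)$, uniformly on compact sets. Two fixed compact sets in different charts are disjoint for small $\varepsilon$, since $z_1z_2=1/\varepsilon$.

**(b)** If $c(t)\ne0$, let $m(t)$ be the point $y=\sqrt\varepsilon\,\operatorname{sign}c(t)$ of the fiber over $t$. At this point

$$
P=\varepsilon^{3/2}\bigl(|c(t)|+O(\sqrt\varepsilon)\bigr).
$$

Hence, for small $\varepsilon$, one has $P>0$ at $m(t)$, and $m(t)$ lies outside any fixed compact set in either chart.

**(c)** Over $t_k$, one has $P<0$ at every point where both $G_1(t_k,z_1)<0$ and $G_2(t_k,z_2)<0$. At $y=\infty$ the first inequality suffices, and at $y=0$ the second one does.

### 4.3. The count of components

**4.3.1. Ovals.** An oval of $f_i$ contains no zero of $c$. Hence it gives a compact component of $\{G_i\ge0\}$ in the chart $(t,z_i)$. Enclose this component in a slightly larger closed disk, with $G_i<0$ on its boundary. Choose a test point inside, with $G_i>0$.

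The disks in one chart can be chosen pairwise disjoint, and disjoint from the fibers over the run and over the barriers. Include their boundaries in $\Gamma$. By (a), for small $\varepsilon$ we obtain $\omega$ disjoint disks on which $P$ has the required signs.

**4.3.2. The run.** Let $I$ be the common run. Over a node $t_k\in I$ we have $f_i(t_k,x+\xi_i)=x^2(x+\alpha_i)$. The simple root is the largest one, so $\alpha_i(t_k)<0$. The double point has two real branches, so the quadratic polynomial

$$
G_i(t_k,z)=\alpha_iz^2+\beta_iz+\gamma_i
$$

has two distinct real roots.

It follows that the two smaller roots of $f_i$ give two roots $z_i^-(t)<z_i^+(t)$ of $G_i$ that are continuous and bounded on all of $I$. The third root of $G_i$ stays outside $[z_i^-,z_i^+]$ and tends to infinity at the nodes. Hence, for a small $\theta>0$, one has $G_i<0$ on the upper and lower edges of the compact band

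$$
W_i=\{\,t\in I,\ \ z_i^-(t)-\theta\le z_i\le z_i^+(t)+\theta\,\}.
$$

Over each node in $I$, one also has $G_i<0$ everywhere outside $W_i$.

Include in $\Gamma$ the upper and lower edges of $W_1$ and $W_2$. Include also the parts outside $W_1\cup W_2$ of the $r$ fibers over the nodes in $I$. By (a) and (c), $P<0$ on these sets.

The nodes divide $I$ into $r-1$ open intervals. For each of them, the part of $\Sigma_{\mathbb R}\smallsetminus(W_1\cup W_2)$ lying over it is an open set whose boundary is contained in $\Gamma$. By (b), this set contains a test point $m(t)$.

**4.3.3. Barriers.** If $t_k$ is a barrier, the quadratic part

$$
\alpha_i(t_k)\,x^2+\beta_i(t_k)\,c'(t_k)\,x\,(t-t_k)+\gamma_i(t_k)\,c'(t_k)^2(t-t_k)^2
$$

of $f_i(t,x+\xi_i)$ is negative definite. Thus $G_i(t_k,z)<0$ for all real $z$. By (c), $P<0$ on the whole real fiber over $t_k$. Include these $s$ fibers in $\Gamma$.

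The complement of the barriers in $\mathbb RP^1$ has $\max(s,1)$ components. In each of them, choose a finite point $t\notin I$ with $c(t)\ne0$, and take $m(t)$ for a test point.

**4.3.4. End of the proof.** Fix $\varepsilon$ small enough for these finitely many conditions. Each disk of 4.3.1, and each open set of 4.3.2, has its boundary in $\Gamma$ and contains exactly one test point. The remaining test points are separated from one another by the fibers over the barriers. Hence all test points lie in distinct components of $\Sigma_{\mathbb R}\smallsetminus\Gamma$. Theorem 4.0.1 is proved. ∎

## 5. Applications

### 5.1. Proof of Theorem 1.2.2

Let $d=p+2$. In each of the three cases below, $f$ is the curve of index $n$ given by Proposition 3.3.1. One always has $5\le r\le n+3\le4n-3$, as that proposition requires.

**5.1.1. The case $p=2n-2$, $n\ge3$.** Write $n+2=r+s$, with $r\equiv1\pmod4$ and $0\le s\le3$, and take $e=1$. The curve $f$ has $2n=d$ nodes and $4n-2$ ovals.

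Apply Theorem 4.0.1 to $f_1=f_2=f$. We get

$$
b_0\ge 8n-4+(r-1)+\max(s,1)=\begin{cases}9n-3,&s>0,\\ 9n-2,&s=0.\end{cases}
$$

Here $9n-3=\lfloor9p/2\rfloor+6$, and $s=0$ if and only if $p\equiv4\pmod8$.

**5.1.2. The case $p=2n-1$, $n\ge2$, $n\not\equiv3\pmod4$.** Write $n+3=r+s$ in the same way, and take $e=1$. The curve $f$ has $2n+1=d$ nodes and $4n-3$ ovals. The curve $f'$ of Proposition 3.4.2 has $4n+2$ ovals.

Theorem 4.0.1, applied to $f$ and $f'$, gives

$$
b_0\ge 8n-1+(r-1)+\max(s,1)=\begin{cases}9n+1,&s>0,\\ 9n+2,&s=0.\end{cases}
$$

Here $9n+1=\lfloor9p/2\rfloor+6$, and $s=0$ if and only if $p\equiv3\pmod8$.

**5.1.3. The case $p=2n-1$, $n\equiv3\pmod4$.** This is the case $p\equiv5\pmod8$. Take $r=n+2$, $s=0$ and $e=2$. The curve $f$ has $2n$ nodes and $4n-3$ ovals. It is also singular over $t=0$, since $a$ and $b$ have double zeros there.

The curve $f'$ is singular over the same $2n+1=d$ points, and it has $4n+3$ ovals. Hence

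$$
b_0\ge8n+(n+1)+1=9n+2=H(p).\qquad∎
$$

### 5.2. Remarks and open questions

**5.2.1. Extremal properties.** For $p\equiv4\pmod8$, formulas (2.1) and (2.2) show that our surfaces have $u+v=1$. The fiber class is real and is not proportional to $K$, so $v\ge1$. Hence these are $M$-surfaces with $\chi(X_{\mathbb R})=h^{1,1}-2$.

For $p\ne6$, our surfaces have

$$
b_0-\tfrac12h^{1,1}=H(p)-4p-7,
$$

which is $\lfloor p/2\rfloor-1$ or $\lfloor p/2\rfloor$. Thus the bound $b_0\le h^{1,1}/2$ for elliptic surfaces fails by a linear amount as soon as the genus of the fiber is two.

**5.2.2. Genus six.** By (2.1) and (2.2), a surface with $p_g=6$ and $34$ components would have $K^2=8$ and $v=0$. In Horikawa's classification [Ho], this leaves only double planes branched along a curve of degree ten. I do not know whether such a surface exists.

**5.2.3. Quintics.** For $p=4$ we obtain $25$ components on a surface with $K^2=4$. Quintics have the same geometric genus but $K^2=5$, and the construction does not apply to them.

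**5.2.4. Deformations.** It would be interesting to classify the surfaces with $H(p)$ components up to equivariant deformation. In particular, does each deformation class on the Noether line contain a surface glued from two elliptic ones?
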